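\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\KAi}{K_{\rm Airy}}
\renewcommand{\Re}{\operatorname{Re}}

\title{On the Soft-Edge Scaling Limit of Interacting Bose Gases:\\ an Exactly Solvable Deformation of the Tracy--Widom Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the soft-edge scaling limit of a trapped one-dimensional Bose gas in the regime where the repulsion survives in the limit. The ground state near the edge converges in trace norm. The limit does not depend on the trap or on the shape of the interaction, only on one coupling constant $c$, and we compute it in closed form. The rightmost particle follows a distribution $F_c$ that tends to the Tracy--Widom law as $c\to\infty$ and, after rescaling, to the Gumbel law as $c\to0$. For $N$ Lieb--Liniger bosons in a harmonic trap, this crossover takes place at couplings of order $N^{1/8}$. The proof extends the Borodin--Olshanski method from spectral projections to ground states of the Zamolodchikov--Faddeev algebra. It needs no asymptotics of eigenfunctions and no integrability of the trapped system.
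\end{abstract}

\section{Introduction}

We consider bosons on the real line with the Hamiltonian
\begin{equation}\label{eq:H}
H_n=\sum_{i=1}^N\big(-\partial_i^2+U_n(x_i)\big)+\sum_{i<j}w_n(x_i-x_j),\qquad w_n\ge0,
\end{equation}
where the chemical potential is included in $U_n$. By a \emph{ground state} we mean a normalized symmetric function $\Psi_n(x_1,\dots,x_N)$ that minimizes the energy among all such functions and all $N\ge0$. The density $|\Psi_n|^2$ defines a point process.

For impenetrable bosons, $w_n=\infty\cdot\delta$, the ground state is the modulus of a Slater determinant \cite{Gir}. The process is then determinantal, and its kernel is the projection onto the negative spectrum of $-d^2/dx^2+U_n$. At a soft edge one scales the coordinates so that $U_n(x)\to x$. The limit is the corresponding projection $\KAi$ of
\[
L=-\frac{d^2}{dx^2}+x,
\]
and the rightmost particle follows the Tracy--Widom law \cite{TW}
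\begin{equation}\label{eq:TW}
F_{\rm TW}(s)=1+\sum_{l\ge1}(-1)^l\int_{s<u_1<\dots<u_l}\det_{i,j=1}^l\KAi(u_i,u_j)\,du.
\end{equation}
Bornemann \cite{Bor}, building on an idea of Borodin and Olshanski \cite{BO}, showed that the limit kernel, in the sense of strong convergence, can be read off from the limit of the differential operators. Deleporte and Lambert \cite{DL} proved locally uniform convergence of the kernels for smooth potentials in every dimension.

We ask what replaces $\KAi$ and \eqref{eq:TW} if the repulsion is finite and remains so in the limit, $w_n\to2c\delta$. There is then no correlation kernel to start from. Even for the contact interaction of Lieb and Liniger \cite{LL}, a trap in general destroys the solvability by the Bethe ansatz.

\subsection*{Edge regimes of interacting gases}

The physics literature describes two extreme regimes.
\begin{enumerate}
\item For weak repulsion the edge is treated by Gross--Pitaevskii theory. Dalfovo, Pitaevskii and Stringari \cite{DPS} found a boundary layer governed by the Painlev\'e~II equation. In our units its density is $q^2/c$, where $q$ is the Hastings--McLeod solution \cite{HM} of $q''=xq+2q^3$ with $q\sim\Ai$ at $+\infty$.
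\item For strong repulsion, St\'ephan \cite{Ste} argued that the dilute edge behaves like free fermions and obeys the Tracy--Widom law. He confirmed this numerically for a spin chain.
\end{enumerate}
Energies and macroscopic densities are understood rigorously in a wide range of parameters, see Lieb, Seiringer and Yngvason \cite{LSY} and Agerskov, Reuvers and Solovej \cite{ARS}. Such results do not resolve single particles at the edge. We know of no earlier description, rigorous or heuristic, of the edge statistics between the two regimes above.

\subsection*{The Borodin--Olshanski method with interaction}

A Fermi sea is characterized by the fact that neither adding nor removing a particle lowers the energy; this is the algebraic notion of a ground state \cite[Section~5.3.3]{BR}. We use the same characterization, in three steps.

First, we replace the fermionic operators by the Zamolodchikov--Faddeev operators $R^*(f)$, $R(f)$ of the Lieb--Liniger gas \cite{CTW,LM}. They turn out to be bounded, and they leave alone all particles to the left of the support of $f$.

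Second, a constant force is compatible with the Bethe ansatz \cite{JGPB}. On the part of the line where the potential is linear, this gives the commutator $[H,R^*(f)]=R^*(Lf)$. Hence every limit state is annihilated by $R(f)$ if $f$ has positive $L$-energy, and by $R^*(f)$ if $f$ has negative $L$-energy. The trap away from the edge plays no role.

Third, these conditions and the exchange relations form a scalar Riemann--Hilbert problem for each correlation function, similar to the form factor equations \cite{Smi}. We show that it has just one admissible solution. That solution is a rational version of the correlation function of Jing's Hall--Littlewood vertex operators \cite{Jing}.

\subsection*{The main result}

We make the following assumptions on \eqref{eq:H}.
\begin{itemize}
\item[(H1)] Each $U_n$ is continuous and tends to $\infty$ as $|x|\to\infty$. Further, $U_n(x)\to x$ locally uniformly, $U_n(x)\ge-C(1+|x|)$ with $C$ independent of $n$, and
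\[
\lim_{b\to\infty}\liminf_{n\to\infty}\inf_{x\ge b}U_n(x)=\infty.
\]
\item[(H2)] There are numbers $c_n\to c\in(0,\infty)$ such that either $w_n=2c_n\delta$ (we then put $\epsilon_n=0$), or $w_n(x)=2c_n\epsilon_n^{-1}w(x/\epsilon_n)$ with $\epsilon_n\to0^+$. Here $w\ge0$ is continuous, even and compactly supported, with $w(0)>0$ and $\int w=1$.
\end{itemize}

Let $\W_N=\{x_1>\dots>x_N\}$. Restriction to $\W_N$, multiplied by $\sqrt{N!}$, identifies the symmetric functions in $L^2(\R^N)$ with $L^2(\W_N)$, and we use both pictures. The Fock space $\F=\bigoplus_NL^2(\W_N)$ factorizes as $\F_{>s}\otimes\F_{\le s}$ according to the particles to the right and to the left of $s$. We write $\varrho_n^s$ for the reduced density matrix of $\Psi_n$ on $\F_{>s}$. It determines all observables located in $(s,\infty)$.

For $x,y\in\R^m$ we define, with $G_0=1$,
\begin{multline}\label{eq:G}
G_m(x;y)=\frac1{c^m}\int\prod_{i,j=1}^m\frac{z_i+w_j+c}{z_i+w_j}\prod_{i<j}\frac{(z_i-z_j)(w_i-w_j)}{(z_i-z_j+c)(w_i-w_j+c)}\\
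\times\prod_{j=1}^me^{z_j^3/3-x_jz_j}\,e^{w_j^3/3-y_jw_j}\,\frac{dz_j}{2\pi i}\frac{dw_j}{2\pi i},
\end{multline}
where all variables run upwards along $1+i\R$. For example,
\begin{equation}\label{eq:G1}
G_1(x;y)=\KAi(x,y)+c^{-1}\Ai(x)\Ai(y).
\end{equation}

\begin{Theorem}\label{thm:main}
Assume {\rm(H1)} and {\rm(H2)}, and let $\Psi_n$ be ground states of $H_n$. For every $s\in\R$, the operators $\varrho_n^s$ converge in trace norm to a density matrix that depends only on $c$ and $s$. It commutes with the particle number, and its $m$-particle block has the kernel
\begin{equation}\label{eq:rho}
\sum_{l\ge0}(-1)^l\int_{s<u_1<\dots<u_l}G_{m+l}(x,u;y,u)\,du,\qquad x,y\in\W_m\cap(s,\infty)^m,
\end{equation}
the series being convergent in trace norm.

In particular, the law of the configuration in $(s,\infty)$ converges in total variation, and
\begin{equation}\label{eq:F}
\mathbb P(x_{\max}\le s)\to F_c(s)=1+\sum_{l\ge1}(-1)^l\int_{s<u_1<\dots<u_l}G_l(u;u)\,du.
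\end{equation}
Here $F_c$ is a probability distribution function, and the partial sums in \eqref{eq:F} are alternately upper and lower bounds for it.
\end{Theorem}

The family $F_c$ joins random matrix statistics to the statistics of independent particles.

\begin{Theorem}\label{thm:ends}
Let $I(s)=\int_s^\infty\Ai(x)^2dx$.
\begin{itemize}
\item Strong repulsion: $F_c(s)\to F_{\rm TW}(s)$ as $c\to\infty$.
\item Weak repulsion: if $I(s_c)=c$, then $F_c\big(s_c+t/(2\sqrt{s_c})\big)\to\exp(-e^{-t})$ as $c\to0$.
\item Right tail: for fixed $c$ and $s\to\infty$,
\[
1-F_c(s)\sim\frac{I(s)}c\sim\frac{e^{-\frac43s^{3/2}}}{8\pi cs}.
\]
\end{itemize}
\end{Theorem}

The tail of $F_{\rm TW}$ is $e^{-\frac43s^{3/2}}/(16\pi s^{3/2})$. So no two of the laws $F_c$ and $F_{\rm TW}$ are related by an affine change of variables.

For the standard model of a trapped gas we obtain a statement at fixed particle number.

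\begin{Theorem}\label{thm:harm}
Let $E_M$ be the lowest eigenvalue of
\[
\sum_{i=1}^M(-\partial_i^2+x_i^2)+2\kappa\sum_{i<j}\delta(x_i-x_j),\qquad\kappa=\kappa_N,
\]
and suppose that $\kappa_N^8/N\to12c^9$ with $0<c<\infty$. Put $\mu_N=E_N-E_{N-1}$ and $\sigma_N=(4\mu_N)^{-1/6}$. Then $\mu_N\sim(3\kappa_NN/2)^{2/3}$, and the $N$-particle ground state satisfies
\[
\mathbb P\big(x_{\max}\le\sqrt{\mu_N}+\sigma_Ns\big)\to F_c(s).
\]
The other conclusions of Theorem~\ref{thm:main} hold in the same scaling.
\end{Theorem}

\begin{Remark}
The second term of \eqref{eq:G1} agrees, including its constant, with the tail of the Gross--Pitaevskii density $q^2/c$. We expect that $c$ times the mean density of the limit process tends to $q^2$ as $c\to0$, but we do not prove this.
\end{Remark}

\subsection*{Outline of the paper}

Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Section~\ref{sec:appl} applies it to general semiclassical traps and derives Theorems~\ref{thm:ends} and~\ref{thm:harm}. The appendices contain a causality property of Bethe wave functions and two facts on the energies $E_M$.

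\section{Proof of the main result for trapped Bose gases}\label{sec:proof}

Throughout, $n$ is large, and $C$ denotes positive constants that depend neither on $n$ nor on the wave function. We write $\langle g\rangle_\Psi=\int g|\Psi|^2$, and $N_J$ is the number of particles in $J$.

\subsection*{Preparatory Step 1: local energy bounds}

Fix an integer $s$. Let $H_n'$ be the Hamiltonian in which the edge has been made exact on $(s,\infty)$. That is, the potential equals $x$ there, pairs in $(s,\infty)$ interact by $2c\delta$, pairs on opposite sides of $s$ do not interact, and nothing is changed in $(-\infty,s]$.

Both $H_n$ and $H_n'$ are defined by their quadratic forms $Q_n$, $Q_n'$ on symmetric $H^1$ functions of finite potential energy. Let $Q$ be either form, $U$ its potential, and $E$ its infimum over normalized states with any particle number. We put $\|\Psi\|_Q^2=Q(\Psi)+(1-E)\|\Psi\|^2$.

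The next lemma combines local exclusion, as in \cite{LPS}, with localization in Fock space, as in \cite{Lew}.

\begin{Lemma}\label{lem:apriori}
The infimum $E$ is finite and attained. With $\chi(x)=\frac12\min(1,e^x)$ and $N_j=N_{(j,j+1]}$,
\begin{equation}\label{eq:apriori}
\sum_i\int\chi(x_i)^2\Big(|\partial_i\Psi|^2+\big(1+U_+(x_i)\big)|\Psi|^2\Big)+\sum_{j\in\mathbb Z}\chi(j)^2\langle N_j^2\rangle_\Psi\le C\|\Psi\|_Q^2.
\end{equation}
\end{Lemma}

\begin{proof}
We first show that $k\ge2$ particles in a cell $(j,j+1]$, with free boundary conditions, have kinetic plus interaction energy at least $k^2/C$. On an interval of length $\ell$ containing $y$ we have, for $\eta>0$,
\begin{equation}\label{eq:poinc}
\|u\|^2\le(1+\eta)\,\ell\,|u(y)|^2+(1+\eta^{-1})\,\ell^2\|u'\|^2.
\end{equation}
For a contact interaction, take $y$ to be the position of a second particle. It follows that two particles in an interval of length $\ell\le1$ have energy at least $1/(C\ell)$. Now divide the cell into $m=\lfloor k/2\rfloor$ equal intervals. For each distribution of the particles among them there are at least $(k-m)/2$ disjoint pairs that share an interval. This gives the claim.

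For a smeared interaction, choose an integer $p\asymp1/\epsilon_n$ with $w_n\ge p/C$ on $[-1/p,1/p]$. Averaging \eqref{eq:poinc} over the $y$ within distance $1/p$ of the second particle gives the same two-particle bound for $\ell\ge1/p$. This covers $k\le2p$. If $k>2p$, then at least $k^2/(4p)$ pairs lie within distance $1/p$, and each costs $p/C$.

Since $U\ge1$ outside a bounded set, summation over the cells shows that the lowest $N$-particle energy tends to $\infty$ with $N$. Each sector has compact resolvent, so $E$ is attained.

Next put $\bar\chi=\sqrt{1-\chi^2}$. For $S\subset\{1,\dots,N\}$ consider
\[
\Psi_S=\Psi\prod_{i\in S}\bar\chi(x_i)\prod_{i\notin S}\chi(x_i).
\]
Apply $Q\ge E$ to $\Psi_S$ as a function of the variables in $S$, integrate over the other variables, and sum over $S$. Since $\sum_S|\Psi_S|^2=|\Psi|^2$, the IMS localization formula gives
\[
Q(\Psi)-E\|\Psi\|^2\ge\sum_i\int\Big(|\partial_i(\chi(x_i)\Psi)|^2+(\chi^2U-\chi'^2-\bar\chi'^2)(x_i)|\Psi|^2\Big)+W.
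\]
Here $W$ is the interaction energy with the weight $1-\bar\chi(x_i)^2\bar\chi(x_j)^2\ge\chi(x_i)^2$ attached to the pair $i,j$.

Use $|\partial(\chi\Psi)|^2\ge\frac12\chi^2|\partial\Psi|^2-\chi'^2|\Psi|^2$ and $\chi'^2+\bar\chi'^2\le C\chi^2\,1_{x<0}$. By (H1), all negative terms then come from cells with $j\le C$, and cell $j$ contributes at most $C\chi(j)^2(1+|j|)\langle N_j\rangle_\Psi$. The cell estimate absorbs these terms into a fraction of the kinetic and interaction energy, at the total price $C\sum_{j\le C}\chi(j)^2(1+|j|)^2\|\Psi\|^2$. This sum is finite. Together with $U\ge1$ on the remaining cells, we obtain \eqref{eq:apriori}.
\end{proof}

In particular, for large $b$,
\begin{equation}\label{eq:tail}
\langle N_{(b,\infty)}\rangle_\Psi\le C\|\Psi\|_Q^2\Big/\inf_{x\ge b}U(x).
\end{equation}

\begin{Lemma}\label{lem:agmon}
There is $\eta>0$ such that $\big\langle\exp\big(\eta N_{(s,\infty)}^{5/4}\big)\big\rangle_{\Psi_n}\le C$.
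\end{Lemma}

\begin{proof}
Let $Y=\sum_i\min(1,(x_i-s+1)_+)$, $h=\eta Y^{5/4}$ and $\Phi=e^h\Psi_n$. The eigenvalue equation gives
\[
Q_n(\Phi)-E\|\Phi\|^2=\langle|\nabla h|^2\rangle_\Phi\le\eta^2\langle Y+N_{s-1}^2\rangle_\Phi.
\]
For small $\eta$, \eqref{eq:apriori} therefore yields $\langle Y\rangle_\Phi\le C\|\Phi\|^2$. So half of the mass of $\Phi$ lies in $\{Y\le2C\}$, where $h$ is bounded. Hence $\|\Phi\|$ is bounded, and $Y\ge N_{(s,\infty)}$ gives the assertion.
\end{proof}

\subsection*{Preparatory Step 2: comparison with the exact edge}

We write $\mathcal E_n$, $\mathcal E_n'$ for the infima of $Q_n$, $Q_n'$.

\begin{Lemma}\label{lem:compare}
There are $\Phi_n\in D(H_n')$ with $\|\Phi_n-\Psi_n\|\to0$ and $\|(H_n'-\mathcal E_n')\Phi_n\|\to0$.
\end{Lemma}

\begin{proof}
For $M\ge1$ put
\[
Y=\sum_i(x_i-s+2)_+,\qquad\vartheta=\frac\pi2\min\big(1,(Y/M-1)_+\big),\qquad\zeta=\cos\vartheta.
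\]
Let $\Psi$ be a ground state of either form $Q$. Since $|\nabla\vartheta|^2\le CM^{-2}N_{(s-2,\infty)}$, the IMS formula for $\cos\vartheta$, $\sin\vartheta$ and Lemma~\ref{lem:apriori} give
\[
Q(\zeta\Psi)-E\|\zeta\Psi\|^2\le CM^{-2}.
\]
By \eqref{eq:apriori}, \eqref{eq:tail} and (H1), the variables $Y$ are tight as $n\to\infty$. Thus $\|\zeta\Psi-\Psi\|\to0$ if $M=M_n\to\infty$.

On the support of $\zeta$ there are at most $2M$ particles in $(s-1,\infty)$, and none beyond $s+2M$. So $\zeta\Psi$ lies in both form domains. To compare the interactions, freeze the right member $y>s$ of a pair and integrate over the left one. For $u\in H^1$,
\[
\Big|\int_{x<y}w_n(x-y)|u(x)|^2dx-c|u(y)|^2\Big|\le C\big(\epsilon_n^{1/2}+|c_n-c|\big)\|u\|^2_{H^1(y-1,y)},
\]
where the integral is read as $c_n|u(y)|^2$ in the contact case. Summing over ordered pairs and applying \eqref{eq:apriori} to $\zeta\Psi$, we get
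\[
|Q_n(\zeta\Psi)-Q_n'(\zeta\Psi)|\le CM\Big(\epsilon_n^{1/2}+|c_n-c|+\sup_{s\le x\le s+2M}|U_n(x)-x|\Big).
\]
This tends to zero if $M_n\to\infty$ slowly enough.

Using the ground state of each form as a trial state for the other shows that $\mathcal E_n-\mathcal E_n'\to0$. Consequently $Q_n'(\zeta\Psi_n)-\mathcal E_n'\|\zeta\Psi_n\|^2\to0$. Let $\Phi_n$ be the projection of $\zeta\Psi_n$ onto the spectral interval $[0,\eta_n]$ of $H_n'-\mathcal E_n'$, where $\eta_n\to0$ slowly.
\end{proof}

\subsection*{Preparatory Step 3: creation and annihilation operators}

Let $\nu(dt)=\delta_0(dt)-2ce^{-ct}1_{t>0}\,dt$. Its Fourier transform $\int e^{ikt}\nu(dt)=(k-ic)/(k+ic)$ is the two-body scattering matrix. Acting on the $j$th and $(j+1)$st variables, put
\[
(T_j\Phi)(\dots,u,v,\dots)=\int\Phi(\dots,v-t,u+t,\dots)\,\nu(dt).
\]
In Fourier variables, $T_j$ is the transposition times the scattering matrix at $k_j-k_{j+1}$. So the $T_j$ generate a unitary representation of the symmetric group that commutes with the Laplacian.

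Let $\B_N\subset L^2(\R^N)$ be the space of invariant vectors and $P_N$ the projection onto it. Equivalently, $\Phi\in\B_N$ if $(\partial_j-\partial_{j+1}-c)\Phi$ is antisymmetric in $x_j,x_{j+1}$ for each $j$. These $\Phi$ are the superpositions of Bethe wave functions, continued from $\W_N$ to $\R^N$. We use the Plancherel theorem of the repulsive Lieb--Liniger gas in the following form.

\begin{Theorem}[see \cite{Gut,HO}]\label{thm:planch}
Restriction to $\W_N$ is a bijection from $\B_N$ onto $L^2(\W_N)$. Its inverse $\Psi\mapsto\Psi^\sharp$ satisfies $\|\Psi^\sharp\|^2=N!\,\|\Psi\|^2$ and carries $-\Delta+2c\sum_{i<j}\delta(x_i-x_j)$ into $-\Delta$.
\end{Theorem}

For $f\in L^2(\R)$ and $\Psi\in L^2(\W_N)$ we define
\begin{equation}\label{eq:R}
(R(f)\Psi)^\sharp=\int\overline{f(y)}\,\Psi^\sharp(y,\cdot)\,dy,\qquad(R^*(f)\Psi)^\sharp=(N+1)P_{N+1}(f\otimes\Psi^\sharp).
\end{equation}
These operators are adjoint to each other, and $\|R(f)\Psi\|\le\sqrt N\|f\|\|\Psi\|$. We write $\tau_tf=f(\cdot-t)$.

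\begin{Lemma}\label{lem:R}
\begin{enumerate}
\item[(i)] The exchange relations hold:
\begin{align}
R^*(f)R^*(g)&=\int R^*(\tau_{-t}g)R^*(\tau_tf)\,\nu(dt),\label{eq:ex1}\\
R(g)R^*(f)&=\langle g,f\rangle+\int R^*(\tau_tf)R(\tau_tg)\,\nu(dt).\label{eq:ex2}
\end{align}
\item[(ii)] For $f\in H^1(\R)$, the operator $R(f)$ is bounded on $\F$, and
\begin{equation}\label{eq:bound}
\int_0^\infty e^{-ct}R^*(\tau_tf)R(\tau_tf)\,dt\le\frac{\|f\|^2}c,\qquad\|R(f)\|^2\le\|f\|^2+\frac2c\|f\|\|f'\|.
\end{equation}
\item[(iii)] For $s\in\R$ and $f\in C_0^\infty(s,\infty)$, the operator $R(f)$ acts on the factor $\F_{>s}$ only. These operators and their adjoints generate a weakly dense subalgebra of the bounded operators on $\F_{>s}$.
\item[(iv)] For integer $s$ and $f\in C_0^\infty(s,\infty)$, both $R^*(f)$ and $R(f)$ preserve the domain of $H_n'$ (sector by sector), and
\[
[H_n',R^*(f)]=R^*(Lf),\qquad[H_n',R(f)]=-R(Lf).
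\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) The adjoint of \eqref{eq:ex1} is the statement $T_1\Psi^\sharp=\Psi^\sharp$. For \eqref{eq:ex2}, split the symmetric group into cosets to get
\[
(N+1)P_{N+1}(f\otimes\Psi^\sharp)=f\otimes\Psi^\sharp+N(1\otimes P_N)T_1(f\otimes\Psi^\sharp),
\]
and integrate the first variable against $\bar g$.

(ii) Fix a unit vector $\Psi\in L^2(\W_N)$ and put
\[
a(t)=\|R(\tau_tf)\Psi\|^2,\qquad A(t)=\int_0^\infty e^{-cu}a(t+u)\,du.
\]
Then $A'=cA-a$, and \eqref{eq:ex2} reads
\[
0\le\|R^*(\tau_tf)\Psi\|^2=\|f\|^2+a-2cA=\|f\|^2-A'-cA.
\]
Since $A$ is bounded, integration of $(e^{ct}A)'\le e^{ct}\|f\|^2$ from $-\infty$ gives $A\le\|f\|^2/c$. This is the first bound, and it holds for all $f\in L^2$. Next, $|a'(t)|\le2\|R(\tau_tf)\Psi\|\|R(\tau_tf')\Psi\|$. The Cauchy--Schwarz inequality and the first bound give $|A'|\le2\|f\|\|f'\|/c$. Now use $a=cA-A'$.

(iii) Write a point of $\W_{N-1}$ as $(x',x'')$, where $x'$ consists of the $m$ coordinates larger than $s$. For almost every $x''$, the function $\Psi^\sharp(\cdot,x'')$ belongs to $\B_{m+1}$ and agrees with $\Psi(\cdot,x'')$ on $\W_{m+1}\cap(s,\infty)^{m+1}$. By Lemma~\ref{lem:causal}, its values on all of $(s,\infty)^{m+1}$ are obtained from this restriction by a linear map that does not depend on $x''$. This proves the first assertion.

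A vector in $\F_{>s}$ annihilated by all these $R(f)$ is a multiple of the vacuum, by \eqref{eq:R}. A vector orthogonal to all $R^*(f_1)\cdots R^*(f_N)\,\mathrm{vac}$ has $\Psi^\sharp=0$ on $(s,\infty)^N$ for every $N$, so the vacuum is cyclic. Hence the commutant is trivial, and the bicommutant theorem applies.

(iv) The form $Q_n'$ is the sum of three parts.

The first is the Lieb--Liniger form with coupling $c$. By Theorem~\ref{thm:planch} it equals $\|\nabla\Psi^\sharp\|^2/N!$. By \eqref{eq:R}, the operators $R(f)$ and $R^*(f)$ preserve its domain, and its commutator with $R^*(f)$ is $R^*(-f'')$.

The second is $X_s=\sum_{x_i>s}x_i$. The $T_j$ commute with $X=\sum_ix_i$, so $e^{iaX}R^*(f)e^{-iaX}=R^*(e^{iax}f)$. By (iii) the same holds with $X_s$ in place of $X$. Differentiating at $a=0$ shows that $R(f)$ and $R^*(f)$ preserve the domain of $X_s$, hence by interpolation its form domain, and that $[X_s,R^*(f)]=R^*(xf)$.

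The third part consists of the potential $U_n$ and the pair interaction $w_n-2c\delta$, both for particles in $(-\infty,s]$ only. By (iii) it commutes with $R^*(f)$. For the contact terms, note that on $H^1$ they are limits of bounded multiplication operators on $\F_{\le s}$.

Altogether, for $\Xi$ and $\Phi$ in the form domain,
\[
Q_n'(\Xi,R^*(f)\Phi)=Q_n'(R(f)\Xi,\Phi)+\langle\Xi,R^*(Lf)\Phi\rangle,
\]
which implies both assertions.
\end{proof}

\subsection*{Limit Step 1: the Fermi sea conditions}

Let $\mathfrak A$ be the unital $C^*$-algebra generated by the $R(f)$ with $f\in H^1(\R)$. It is separable. Let $\omega$ be any subsequential weak-$*$ limit of the states $\langle\Psi_n,\cdot\,\Psi_n\rangle$ on $\mathfrak A$.

Given $f\in C_0^\infty(\R)$, choose an integer $s$ to the left of its support. Test $H_n'-\mathcal E_n'\ge0$ with the vectors $R^*(f)\Phi_n$ and $R(f)\Phi_n$. Lemmas~\ref{lem:compare} and~\ref{lem:R} give, in the limit,
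\begin{equation}\label{eq:ground}
\Re\omega\big(R(f)R^*(Lf)\big)\ge0,\qquad\Re\omega\big(R^*(f)R(Lf)\big)\le0.
\end{equation}
By \eqref{eq:bound}, these inequalities extend to all Schwartz functions.

The Airy transform $(\A h)(x)=\int\Ai(x-v)h(v)\,dv$ is the Fourier multiplier $e^{ik^3/3}$. It is unitary, commutes with translations, preserves the Schwartz space, and satisfies $L\A h=\A(vh)$. Thus the operators
\[
Z(h)=R(\A h)
\]
obey \eqref{eq:ex1}--\eqref{eq:bound} as well.

For $h\in C_0^\infty(0,\infty)$ put $h_t=e^{-tv}h$. By \eqref{eq:ground}, $\omega(Z^*(h_t)Z(h_t))$ is nondecreasing in $t$. By \eqref{eq:bound} it tends to zero as $t\to\infty$. Being nonnegative, it vanishes. For $h\in C_0^\infty(-\infty,0)$ we argue in the same way with $e^{tv}h$ and $Z(h)Z^*(h)$. By the Cauchy--Schwarz inequality, for all $B\in\mathfrak A$,
\begin{equation}\label{eq:sea}
\omega(Z^*(h)B)=0\quad\text{if }h\in C_0^\infty(0,\infty),\qquad\omega(BZ^*(h))=0\quad\text{if }h\in C_0^\infty(-\infty,0).
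\end{equation}

\subsection*{Limit Step 2: the correlation functions}

Put $Z_+=Z^*$ and $Z_-=Z$. Evaluated on real test functions, $\omega(Z_{q_1}(h_1)\cdots Z_{q_k}(h_k))$ defines a tempered distribution. We write it as $\omega(Z_{q_1}(u_1)\cdots Z_{q_k}(u_k))$. Since $\Psi_n$ has a definite particle number, only words with $\sum q_j=0$ contribute.

For a constant real vector field $D$ we have $\int e^{tD}\nu(dt)=(D+c)(D-c)^{-1}$. So the exchange relations say that, inside any word,
\begin{align}
(\partial_u-\partial_{u'}-c)\,Z^*(u)Z^*(u')&=(\partial_u-\partial_{u'}+c)\,Z^*(u')Z^*(u),\label{eq:d1}\\
(\partial_u+\partial_v+c)\,Z^*(u)Z(v)&=(\partial_u+\partial_v-c)\,Z(v)Z^*(u)+c\,\delta(u-v).\label{eq:d2}
\end{align}
Condition \eqref{eq:sea} says that
\begin{equation}\label{eq:supp}
\begin{gathered}
\text{a word beginning with $Z^*(u)$ is supported in $u\le0$,}\\
\text{a word ending with $Z^*(u)$ is supported in $u\ge0$.}
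\end{gathered}
\end{equation}

\subsubsection*{An explicit solution}

For $\sum q_j=0$ define
\begin{equation}\label{eq:free}
\omega_*\big(Z_{q_1}(u_1)\cdots Z_{q_{2m}}(u_{2m})\big)=c^{-m}\int\prod_{i<j}\Big(\frac{a_i-a_j}{a_i-a_j+c}\Big)^{q_iq_j}\prod_je^{-q_ja_ju_j}\frac{da_j}{2\pi i}.
\end{equation}
The contours are vertical lines with $\Re a_1>\dots>\Re a_{2m}$, and the integral is taken after testing with functions in $C_0^\infty$. There are no poles in this region. Letting the real parts tend to zero exhibits \eqref{eq:free} as the Fourier transform of a boundary value of a rational function, so it is a tempered distribution. Moving $\Re a_1\to+\infty$ or $\Re a_{2m}\to-\infty$ proves \eqref{eq:supp} for $\omega_*$.

To check the exchange relations, let $a$, $a'$ be the variables of the two adjacent letters, with $a$ belonging to $u$, and put $p=a-a'$. The factors involving other variables are the same for both orders.

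In \eqref{eq:d1}, the differential operators turn the mutual factor into $-p$ on both sides. There is no pole, so the two contours can be interchanged.

In \eqref{eq:d2}, they turn the mutual factor into $(c^2-p^2)/p$ on both sides, with $\Re p>0$ on the left and $\Re p<0$ on the right. The difference is the residue at $p=0$. There the factors linking the two letters to the others cancel, because the signs $q$ are opposite. What remains is $c\,\delta(u-v)$ times \eqref{eq:free} for the shortened word. Thus $\omega_*$ satisfies \eqref{eq:d1}--\eqref{eq:supp}.

\subsubsection*{Uniqueness}

We show by induction on $m$ that $\omega$ and $\omega_*$ agree on
\begin{equation}\label{eq:word}
Z^*(u)\,Z^*(u_2)\cdots Z^*(u_m)\,Z(v_m)\cdots Z(v_1).
\end{equation}
They agree on the empty word. Let $A$ be the value of $\omega-\omega_*$ on \eqref{eq:word}, and $B$ its value on the word with $Z^*(u)$ moved to the right end. Put
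\[
D_j^-=\partial_u-\partial_{u_j},\qquad D_j^+=\partial_u+\partial_{v_j}.
\]
Move $Z^*(u)$ through the word by \eqref{eq:d1} and \eqref{eq:d2}. The contact terms cancel by the induction hypothesis, which leaves
\[
\prod_{j=2}^m(D_j^--c)\prod_{j=1}^m(D_j^++c)\,A=\prod_{j=2}^m(D_j^-+c)\prod_{j=1}^m(D_j^+-c)\,B.
\]
All these factors are invertible on tempered distributions, with
\[
(D-c)^{-1}=-\int_0^\infty e^{-ct}e^{tD}dt,\qquad(D+c)^{-1}=\int_0^\infty e^{-ct}e^{-tD}dt.
\]
Therefore
\begin{equation}\label{eq:RH}
\mathcal DA:=\prod_{j=2}^m(D_j^--c)\prod_{j=1}^m(D_j^+-c)^{-1}A=\prod_{j=2}^m(D_j^-+c)\prod_{j=1}^m(D_j^++c)^{-1}B.
\end{equation}
By \eqref{eq:supp} and the formulae for the inverses, the left side is supported in $u\le0$ and the right side in $u\ge0$. So $\mathcal DA$ is supported in $u=0$.

Test $\mathcal DA$ in all variables except $u$ with a product of $C_0^\infty$ functions. We claim that the result is an $L^2$ function of $u$, and we treat the contributions of $\omega$ and $\omega_*$ separately.

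For $\omega$, write
\[
\mathcal D=(D_1^+-c)^{-1}\prod_{j=2}^m\Big(1-(\partial_{u_j}+\partial_{v_j})(D_j^+-c)^{-1}\Big).
\]
No derivative in $u$ occurs. Testing with $h(u)$ thus gives a finite sum of integrals, against finite measures in further shift parameters, of expressions
\[
\int_0^\infty e^{-ct}\,\omega\big(Z^*(\tau_{t+t'}h)\,B_t\big)\,dt.
\]
Here $B_t$ is a product of operators $Z$, $Z^*$ evaluated on translates of the other test functions and their derivatives. Its norm is bounded uniformly in all shifts. By the Cauchy--Schwarz inequality and the first bound in \eqref{eq:bound}, the result is at most $C\|h\|_{L^2}$.

For $\omega_*$, name the variables in \eqref{eq:free} $z_1,\dots,z_m,-w_m,\dots,-w_1$. The rational function is then the one in \eqref{eq:G}. After multiplication by the symbol of $\mathcal D$, its dependence on $z_1$ is
\[
-\prod_{j=2}^m(z_1-z_j)\Big/\prod_{j=1}^m(z_1+w_j).
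\]
Move $z_1$ to $i\R$ and the other variables to $1+i\R$. After testing in those variables, the Fourier transform in $u$ is $O((1+|z_1|)^{-1})$, and hence lies in $L^2$.

An $L^2$ function supported in one point vanishes. Thus $\mathcal DA=0$ and $A=0$, which completes the induction.

\subsubsection*{Return to the space variable}

For real $f\in C_0^\infty$ we have $R(f)=Z(\A^{-1}f)$, and
\[
\int e^{-zv}(\A^{-1}f)(v)\,dv=e^{z^3/3}\int e^{-zx}f(x)\,dx,\qquad\Re z>0.
\]
Both $\A^{-1}f$ and $e^{-zv}\A^{-1}f$ are Schwartz functions, so $\A^{-1}f$ is admissible in \eqref{eq:free}. We conclude that
\begin{equation}\label{eq:corr}
\omega\big(R^*(x_1)\cdots R^*(x_m)R(y_m)\cdots R(y_1)\big)=G_m(x;y).
\end{equation}
By \eqref{eq:ex2} every word is an integral of such words, so \eqref{eq:corr} determines $\omega$. Hence the full sequence of states converges to $\omega$.

\subsection*{Limit Step 3: the reduced density matrices}

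Fix $s\in\R$. By \eqref{eq:apriori}, the mean particle number and the mean kinetic energy in $(s,\infty)$ are bounded. By \eqref{eq:tail}, the mean number of particles beyond $b$ is small for large $b$. It follows that the mean number of particles outside the first $k$ Neumann modes of $(s,b)$ is small for large $b$, $k$ and $n$. So the $\varrho_n^s$ are concentrated, up to an arbitrarily small error, on a fixed finite-dimensional subspace of $\F_{>s}$. They therefore form a relatively compact set in trace norm.

Every limit point agrees with $\omega$ on the weakly dense algebra of Lemma~\ref{lem:R}(iii). Hence there is only one, which we call $\varrho^s$.

Like the $\varrho_n^s$, it commutes with the particle number. Write $\varrho^s=\sum_\alpha p_\alpha|\Psi_\alpha\rangle\langle\Psi_\alpha|$ with unit vectors $\Psi_\alpha$ having $N_\alpha$ particles. Lemma~\ref{lem:agmon} and Fatou's lemma give $\sum_\alpha p_\alpha N_\alpha!<\infty$. By \eqref{eq:R} and \eqref{eq:corr}, for $x,y\in(s,\infty)^k$,
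\begin{equation}\label{eq:partial}
G_k(x;y)=\sum_{\alpha:\,N_\alpha\ge k}p_\alpha\int_{\W_{N_\alpha-k}}\overline{\Psi_\alpha^\sharp(x,\xi)}\,\Psi_\alpha^\sharp(y,\xi)\,d\xi.
\end{equation}
By Lemma~\ref{lem:R}(iii), only $\xi$ with all coordinates in $(s,\infty)$ contribute. By Theorem~\ref{thm:planch}, the right side is the kernel of a positive operator of trace at most $\sum_\alpha p_\alpha N_\alpha!/(N_\alpha-k)!$. These traces are summable in $k$, so \eqref{eq:rho} converges in trace norm and may be evaluated term by term in $\alpha$.

Insert \eqref{eq:partial} into \eqref{eq:rho}. The vector $\Psi_\alpha$ contributes an integral over $r=N_\alpha-m$ variables $\xi_1,\dots,\xi_r$ with the weight
\[
\sum_{l=0}^r(-1)^l\,1_{\xi_1<\dots<\xi_l}\,1_{\xi_{l+1}>\dots>\xi_r}.
\]
For $r=0$ the weight is $1$. For $r\ge1$, let $\pi_l$ be the indicator of $\xi_1<\dots<\xi_l>\dots>\xi_r$, with $\pi_0=\pi_{r+1}=0$. The $l$th product of indicators equals $\pi_l+\pi_{l+1}$ almost everywhere. So the sum telescopes to zero, and its partial sums alternate in sign. Only the terms with $N_\alpha=m$ survive. This proves \eqref{eq:rho}, and the case $m=0$ gives \eqref{eq:F} with the alternating bounds.

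It remains to check the limits of $F_c$. By \eqref{eq:tail}, $F_c(s)\to1$ as $s\to\infty$. For the other limit take $0\ne h\in C_0^\infty(-\infty,0)$ and $f_s\in C_0^\infty(s,\infty)$ with $f_s\to\A h$ in $H^1$ as $s\to-\infty$. The vacuum block of $\varrho^s$ gives
\[
F_c(s)\|f_s\|^2\le\omega\big(R(f_s)R^*(f_s)\big)\to\omega\big(Z(h)Z^*(h)\big)=0.
\]
So $F_c(s)\to0$, and Theorem~\ref{thm:main} is proved.\qed

\section{Application to trapped gases}\label{sec:appl}

\subsection*{Semiclassical traps}

Let $V$ be continuous with $V(x)\to\infty$ as $|x|\to\infty$. Suppose that $V(x_*)=\mu$, that $V'(x_*)>0$ exists, and that $V>\mu$ on $(x_*,\infty)$. Consider
\[
\sum_i\big(-\hbar^2\partial_i^2+V(x_i)-\mu\big)+\frac{2g}a\sum_{i<j}w\Big(\frac{x_i-x_j}a\Big),
\]
with $w$ as in (H2) or $w=\delta$. Put $x=x_*+\sigma\xi$ with $\sigma=(\hbar^2/V'(x_*))^{1/3}$, and divide by $\hbar^2/\sigma^2$. The potential becomes
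\[
U_\hbar(\xi)=\frac{V(x_*+\sigma\xi)-\mu}{\sigma V'(x_*)},
\]
which satisfies (H1). The interaction satisfies (H2) if
\[
a=o(\hbar^{2/3}),\qquad g\sim c\,V'(x_*)^{1/3}\hbar^{4/3}.
\]
Theorem~\ref{thm:main} then shows that $(x_{\max}-x_*)/\sigma$ converges in law to $F_c$. No smoothness of $V$ away from $x_*$ is needed, and the trap may have several wells.

\subsection*{The harmonic trap: proof of Theorem~\ref{thm:harm}}

By Lemma~\ref{lem:convex}, $E_M$ is convex in $M$, so $M=N$ minimizes $E_M-\mu_NM$. The $N$-particle ground state is therefore a ground state in our sense for the chemical potential $\mu_N$. The scaling $x=\sqrt{\mu_N}+\sigma_N\xi$ leads to \eqref{eq:H} with
\[
U_N(\xi)=\xi+\sigma_N^4\xi^2,\qquad w_N=2\kappa_N\sigma_N\,\delta.
\]
Lemma~\ref{lem:TF} gives the asymptotics of $\mu_N$, that is, $\sigma_N\sim(12\kappa_NN)^{-1/9}$. Hence $\sigma_N\to0$ and $\kappa_N\sigma_N\to c$, and Theorem~\ref{thm:main} applies.\qed

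\subsection*{The two ends of the family: proof of Theorem~\ref{thm:ends}}

Let $S_l$ denote the $l$th integral in \eqref{eq:F}. Because of the alternating bounds, it suffices to find the limit of each $S_l$.

\emph{Strong repulsion.} As $c\to\infty$, the rational factor in \eqref{eq:G}, including $c^{-m}$, tends to
\[
\frac{\prod_{i<j}(z_i-z_j)(w_i-w_j)}{\prod_{i,j}(z_i+w_j)}=\det_{i,j}\frac1{z_i+w_j}.
\]
For $c\ge1$ it is bounded by a fixed polynomial, while the exponentials decay like Gaussians along the contours. By dominated convergence, $S_l$ tends to the $l$th integral in \eqref{eq:TW}.

\emph{Right tail.} For large $s$, move all contours to $\sqrt s+i\R$. Apart from $c^{-l}$, the rational factor is bounded by $(1+c/(2\sqrt s))^{l^2}$. Moreover,
\[
\int_s^\infty\Big(\int\big|e^{z^3/3-uz}\big|\,|dz|\Big)^2du=\frac\pi{2s}e^{-\frac43s^{3/2}}=O(I(s)).
\]
Hence $S_2=O(I(s)^2)$ for fixed $c$. By \eqref{eq:G1}, $S_1=I(s)/c+O(I(s)/\sqrt s)$. This proves the tail formula.

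\emph{Weak repulsion.} Let $s=s_c+t/(2\sqrt{s_c})$ and $c\to0$. Then $I(s)/c\to e^{-t}$ and $s\asymp|\log c|^{2/3}$. Use the same contours. The rational factor, without $c^{-l}$, is bounded, and it tends to $1$ unless two of the $z_j$, or two of the $w_j$, are within $\sqrt c$ of each other. The moduli of the exponentials are Gaussians of width $s^{-1/4}\gg\sqrt c$, so the exceptional set has vanishing relative weight. Thus
\[
S_l=\frac{(I(s)/c)^l}{l!}+o(1)\to\frac{e^{-lt}}{l!}.\qquad\qed
\]

\appendix
\section{Appendices}

\subsection{Causality of the Bethe continuation}

\begin{Lemma}\label{lem:causal}
If $\Phi\in\B_N$ vanishes almost everywhere on $\W_N\cap(s,\infty)^N$, then it vanishes almost everywhere on $K=(s,\infty)^N$.
\end{Lemma}

\begin{proof}
Integrate the antisymmetric function $(\partial_j-\partial_{j+1}-c)\Phi$ along the segment from a point to its mirror image. This gives
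\begin{equation}\label{eq:volterra}
\Phi(\dots,u,v,\dots)=\Phi(\dots,v,u,\dots)-c\int_0^{v-u}\Phi(\dots,v-t,u+t,\dots)\,dt
\end{equation}
for smooth $\Phi\in\B_N$, and by approximation almost everywhere for all $\Phi\in\B_N$.

Suppose that $\Phi$ vanishes on $K\cap\{|x|\le r\}$, as it does for $r=0$. Let $K'=K\cap\{r<|x|\le r+\eta\}$. The set $K\cap\{|x|\le r+\eta\}$ is convex and invariant under permutations. So for a point of $K'$, the integral in \eqref{eq:volterra} involves only values of $\Phi$ on $K'$. Each line meets $K'$ in a set of length at most $\ell=2(2r\eta+\eta^2)^{1/2}$. Hence an adjacent transposition of the variables changes $\Phi$ by at most $c\ell\|\Phi\|_{L^2(K')}$ in the norm of $L^2(K')$.

Every chamber is reached from $\W_N$ by at most $N^2$ such transpositions, and $\Phi=0$ on $K'\cap\W_N$. Therefore $\|\Phi\|_{L^2(K')}\le C_Nc\ell\|\Phi\|_{L^2(K')}$. So $\Phi=0$ on $K'$ for an $\eta>0$ that can be chosen locally uniformly in $r$. Iteration exhausts $K$.
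\end{proof}

\subsection{Energies of the trapped Lieb--Liniger gas}

We use the notation of Theorem~\ref{thm:harm}, with $E_0=0$. The first lemma holds, with the same proof, for every continuous confining trap. The change of basis in its proof is modelled on the Perron--Frobenius argument of Affleck and Lieb \cite{AL} for anisotropic spin chains.

\begin{Lemma}\label{lem:convex}
For $M\ge1$ we have $E_{M+1}+E_{M-1}\ge2E_M$.
\end{Lemma}

\begin{proof}
Consider $2M$ bosons in the trap, with internal space $\mathbb C^2$ and interaction
\[
\kappa\sum_{i<j}\delta(x_i-x_j)\,(1+\sigma_i^y\sigma_j^y).
\]
On the subspace where exactly $k$ particles have $\sigma^y=1$, this system consists of two independent gases, and its lowest energy is $E_k+E_{2M-k}$. The Hamiltonian commutes with $\Pi=\prod_i\sigma_i^z$, which exchanges $k$ and $2M-k$. So the lowest energy $E^+$ on the subspace $\Pi=1$ satisfies $E^+\le E_{M+1}+E_{M-1}$.

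Now use the eigenbasis of $\sigma^z$, and display only the internal indices $i$, $j$. On $x_i=x_j$, Bose symmetry gives $\Psi_{+-}=\Psi_{-+}$. The interaction density is therefore
\[
\kappa\big(|\Psi_{++}-\Psi_{--}|^2+4|\Psi_{+-}|^2\big).
\]
Replacing every component by its modulus does not increase the energy. So the subspace $\Pi=1$ has a ground state $\Psi$ with nonnegative components.

Let $b_\pm^*$ create a particle with $\sigma^z=\pm1$ in a fixed strictly positive orbital. The vector
\[
(b_+^{*2}+b_-^{*2})^M\,\mathrm{vac}=(b_+^*+ib_-^*)^M(b_+^*-ib_-^*)^M\,\mathrm{vac}
\]
is strictly positive in every component with $\Pi=1$, so it is not orthogonal to $\Psi$. It lies in the subspace $k=M$. Hence $E^+$ is an eigenvalue on that subspace, and $E^+\ge2E_M$.
\end{proof}

\begin{Lemma}\label{lem:TF}
If $\kappa\asymp N^{1/8}$, then $\mu_N\sim\lambda_N:=(3\kappa N/2)^{2/3}$.
\end{Lemma}

\begin{proof}
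Put $\Omega(\lambda)=\min_M(E_M-\lambda M)$. We claim that, for $\lambda\asymp\lambda_N\asymp N^{3/4}$,
\begin{equation}\label{eq:TF}
\Omega(\lambda)\sim-\frac1{4\kappa}\int(\lambda-x^2)_+^2\,dx=-\frac{4\lambda^{5/2}}{15\kappa}.
\end{equation}
A coherent state with amplitude $u$ has energy $\int(u'^2+(x^2-\lambda)u^2+\kappa u^4)$. Take $u(x)=(\lambda/\kappa)^{1/2}v(x/\sqrt\lambda)$ with $v\in C_0^\infty$, and let $v^2$ approach $(1-x^2)_+/2$. The kinetic term is of lower order, and the upper bound follows.

For the lower bound, divide the line into intervals of length $\ell=N^{-1/2}$ with free boundary conditions. If an interval contains $k$ particles, give each pair the fraction $1/(k-1)$ of the kinetic energy of its members, and use \eqref{eq:poinc} with $\eta=2\kappa\ell k$. The kinetic plus interaction energy in the interval is then at least
\[
\frac{\kappa k(k-1)}{\ell(1+2\kappa\ell k)}.
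\]
Let $k_0=2\lambda\ell/\kappa$, so that $k_0\to\infty$ and $\kappa\ell k_0\to0$. For $k\ge k_0$, this energy exceeds $\lambda k$. For $k\le k_0$, it equals $(1-o(1))\kappa k(k-1)/\ell$. So an interval at distance $x$ from the origin contributes at least
\[
-(1+o(1))\frac\ell{4\kappa}\Big(\lambda-x^2+\frac\kappa\ell\Big)_+^2.
\]
Since $\kappa/\ell=o(\lambda)$, summation gives \eqref{eq:TF}.

If $M$ is a minimizer at $\lambda$, then $\Omega(\lambda')\le\Omega(\lambda)-M(\lambda'-\lambda)$ for all $\lambda'$. So \eqref{eq:TF} implies $M\sim2\lambda^{3/2}/(3\kappa)$. For fixed $\eta\in(0,1)$ and large $N$, the minimizers are thus larger than $N$ at $(1+\eta)\lambda_N$ and smaller than $N$ at $(1-\eta)\lambda_N$. Minimizers are nondecreasing in $\lambda$, and $N$ is a minimizer at $\mu_N$. Hence $|\mu_N/\lambda_N-1|\le\eta$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AL} Affleck I., Lieb E.H., A proof of part of Haldane's conjecture on spin chains, \emph{Lett. Math. Phys.} \textbf{12} (1986), 57--69.
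\bibitem{ARS} Agerskov J., Reuvers R., Solovej J.P., Ground state energy of dilute Bose gases in 1D, arXiv:2203.17183.
\bibitem{Bor} Bornemann F., On the scaling limits of determinantal point processes with kernels induced by Sturm--Liouville operators, \emph{SIGMA} \textbf{12} (2016), 083, arXiv:1104.0153.
\bibitem{BO} Borodin A., Olshanski G., Asymptotics of Plancherel-type random partitions, \emph{J. Algebra} \textbf{313} (2007), 40--60.
\bibitem{BR} Bratteli O., Robinson D.W., \emph{Operator algebras and quantum statistical mechanics 2}, 2nd ed., Springer, Berlin, 1997.
\bibitem{CTW} Creamer D.B., Thacker H.B., Wilkinson D., Gelfand--Levitan method for operator fields, \emph{Phys. Rev. D} \textbf{21} (1980), 1523--1528.
\bibitem{DPS} Dalfovo F., Pitaevskii L., Stringari S., Order parameter at the boundary of a trapped Bose gas, \emph{Phys. Rev. A} \textbf{54} (1996), 4213--4217.
\bibitem{DL} Deleporte A., Lambert G., Universality for free fermions and the local Weyl law for semiclassical Schr\"odinger operators, arXiv:2109.02121.
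\bibitem{Gir} Girardeau M., Relationship between systems of impenetrable bosons and fermions in one dimension, \emph{J. Math. Phys.} \textbf{1} (1960), 516--523.
\bibitem{Gut} Gutkin E., Integrable systems with delta-potential, \emph{Duke Math. J.} \textbf{49} (1982), 1--21.
\bibitem{HM} Hastings S.P., McLeod J.B., A boundary value problem associated with the second Painlev\'e transcendent and the Korteweg--de Vries equation, \emph{Arch. Rational Mech. Anal.} \textbf{73} (1980), 31--51.
\bibitem{HO} Heckman G.J., Opdam E.M., Yang's system of particles and Hecke algebras, \emph{Ann. of Math.} \textbf{145} (1997), 139--173.
\bibitem{Jing} Jing N., Vertex operators and Hall--Littlewood symmetric functions, \emph{Adv. Math.} \textbf{87} (1991), 226--248.
\bibitem{JGPB} Juki\'c D., Gali\'c S., Pezer R., Buljan H., Lieb--Liniger gas in a constant-force potential, \emph{Phys. Rev. A} \textbf{82} (2010), 023606.
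\bibitem{Lew} Lewin M., Geometric methods for nonlinear many-body quantum systems, \emph{J. Funct. Anal.} \textbf{260} (2011), 3535--3595.
\bibitem{LL} Lieb E.H., Liniger W., Exact analysis of an interacting Bose gas.~I, \emph{Phys. Rev.} \textbf{130} (1963), 1605--1616.
\bibitem{LSY} Lieb E.H., Seiringer R., Yngvason J., One-dimensional behavior of dilute, trapped Bose gases, \emph{Comm. Math. Phys.} \textbf{244} (2004), 347--393.
\bibitem{LM} Liguori A., Mintchev M., Fock representations of quantum fields with generalized statistics, \emph{Comm. Math. Phys.} \textbf{169} (1995), 635--652.
\bibitem{LPS} Lundholm D., Portmann F., Solovej J.P., Lieb--Thirring bounds for interacting Bose gases, \emph{Comm. Math. Phys.} \textbf{335} (2015), 1019--1056, arXiv:1402.4463.
\bibitem{Smi} Smirnov F.A., \emph{Form factors in completely integrable models of quantum field theory}, World Scientific, Singapore, 1992.
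\bibitem{Ste} St\'ephan J.-M., Free fermions at the edge of interacting systems, \emph{SciPost Phys.} \textbf{6} (2019), 057, arXiv:1901.02770.
\bibitem{TW} Tracy C.A., Widom H., Level-spacing distributions and the Airy kernel, \emph{Comm. Math. Phys.} \textbf{159} (1994), 151--174.
\end{thebibliography}

\end{document}
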